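# Nilpotents in quantum cohomology and the irrationality of Fano fibrations of index one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that at the generic point of the even big quantum cohomology of a smooth projective $n$-fold, every product of $n+1$ nilpotent elements vanishes. We use this to prove that smooth, sufficiently twisted fibrations in Fano complete intersections of index one over toric bases of any dimension are never rational.

## §0. Introduction

For a smooth complex projective variety $X$ of dimension $n$, let $\ell(X)$ be the largest number of nilpotent elements with nonzero product in the even big quantum cohomology of $X$ at the generic point. We prove that
$$\ell(X)\le n,\qquad\text{and}\qquad \ell(X)\le n-2\ \text{ if $X$ is rational and } n\ge 2 .$$
The first inequality resembles the Briançon–Skoda theorem for Jacobian rings. Pomerleano and Seidel point out in [PS] that this theorem lacked a parallel in quantum cohomology. The second inequality belongs to the theory of atoms of [KKPY]. The irrationality criteria of that theory, such as those of [CCKKM] and [CKPZ], rest on knowing the possible blow-up centres of small dimension. Ours holds in every dimension.

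Our application concerns the following problem.

**Problem.** *Let $X\to B$ be a sufficiently twisted fibration in Fano complete intersections of index one. Is $X$ irrational as soon as it is smooth?*

When $B$ is a point this is the index one case of the question posed in [CCKKM]. It is known there for hypersurfaces ([IM], [dF]) and when the dimension is at least ten times the codimension [Z]. For threefolds fibred in del Pezzo surfaces see [A], [Ch], [P1]. In higher dimension, the method of birational rigidity applies to fibrations satisfying conditions of general position ([P1], [P2]), and degeneration applies to very general ones ([ABP], [KO]).

We answer the question in the following setting. Let $B$ be a smooth projective toric variety, and let $P\to B$ be the projectivisation of a sum of $r+1$ line bundles, $r\ge3$. Let $X\subset P$ be a smooth complete intersection of ample divisors $L_1,\dots,L_c$ whose degrees on the fibres satisfy
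$$d_j\ge2,\qquad d_1+\dots+d_c=r .$$
Write $K_X=K_P+\sum L_j$. The classes $K_X+L_j/d_j$ are trivial on the fibres, so they come from $B$.

*If $\dim X\ge3$ and all the classes $K_X+L_j/d_j$ are nef, then $X$ is not rational.*

For a conic bundle with discriminant $\Delta$, the same expression gives the class $K_B+\frac12\Delta$ of Shokurov's conjecture. That conjecture was proved for threefolds in [CKPZ], which is the closest earlier work. Our result includes every smooth hypersurface of bidegree $(a,r)$ in $\mathbb P^m\times\mathbb P^r$ with $m\ge1$, $r\ge3$ and $(r+1)a\ge r(m+1)$. We do not treat fibres of higher index.

The bound on $\ell(X)$ is proved arithmetically. We use Givental's description [G] of quantum K-theory at roots of unity and a $q$-difference version of Katz's argument [K] on nilpotent $p$-curvature. Chen [C] and Pomerleano–Seidel [PS] applied Katz's method to monotone symplectic manifolds by means of quantum Steenrod operations. Curvatures at roots of unity were studied for quasimap K-theory in [KS] and [BL].

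## §1. A bound for nilpotents

We first fix notation. For a finite-dimensional commutative algebra $\mathcal A$ over a field of characteristic zero, let $\ell(\mathcal A)$ be the largest $k\ge0$ such that the $k$-th power of the nilradical is nonzero. This number does not change under extension of the field.

Let $X$ be smooth, connected and projective of dimension $n$. Put $H=H^{ev}(X,\mathbb C)$ and $\rho=\dim H$. Curve classes are taken modulo torsion. Write $\tau=\tau'+\tau''\in H$, where $\tau'$ is the component in $H^2$. By the string, divisor and dimension axioms, the structure constants of the big quantum product $*_\tau$ are homogeneous series
$$g=\sum_\beta Q^\beta e^{\tau'\cdot\beta}g_\beta(\tau''),\qquad g_\beta\ \text{a polynomial}.\tag{1.1}$$
Such series span an integral domain $R_X$. We define
$$\ell(X)=\ell\big(H\otimes\operatorname{Frac}R_X,\ *_\tau\big).$$
The *order* of a monomial in Novikov variables and auxiliary variables $x$ is its degree with respect to a fixed ample class plus its degree in $x$.

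**Lemma 1.1.** *Let $i:X\to Y$ be an embedding in a smooth projective variety, possibly the identity. Let $\Bbbk\supset\mathbb C$ be a field and $\beta\mapsto c_\beta\in\Bbbk^\times$ a character. Let $\tau(Q_Y,x)\in H\otimes\Bbbk[[Q_Y,x]]$ be such that $\tau'(0,0)\in H^2(X,\mathbb C)$ and $\partial\tau/\partial x(0,0)$ is surjective. Then the substitution $Q^\beta\mapsto c_\beta Q_Y^{i_*\beta}$, $\tau\mapsto\tau(Q_Y,x)$ is injective on $R_X$. In particular $\ell(X)$ can be computed after this substitution.*

*Proof.* For $g\ne0$, consider the finitely many $\beta$ of least degree with $g_\beta\ne0$. The part of the image of $g$ of this degree in $Q_Y$ is
$$\sum c_\beta Q_Y^{i_*\beta}e^{\tau'(0,x)\cdot\beta}g_\beta(\tau''(0,x)).$$
It is nonzero, because $x\mapsto\tau(0,x)$ is a formal submersion and distinct exponentials are linearly independent over polynomials. ∎

Next we recall what we need from quantum K-theory. Identify $K^0(X)\otimes\mathbb C$ with $H$ by the Chern character, and choose $\kappa_1,\dots,\kappa_\rho\in K^0(X)$ forming a basis of $H$. Matrices will refer to this basis. Choose $N$ so that the dual basis $\kappa^\alpha$ for the pairing $\chi(a\otimes b)$ lies in $K^0(X)[1/N]$. Put
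$$R_0=\mathbb Z[1/N][[Q,x_1,\dots,x_\rho]],\qquad \mathcal O=\mathbb C[[z]][[Q,x]].$$
"At the origin" will mean at $Q=x=0$. The Adams operation $\Psi^m$ multiplies $H^{2j}$ by $m^j$, sends $z$ to $mz$, and raises monomials in $Q,x$ to the $m$-th power.

Let $t=\sum x_\alpha\kappa_\alpha$. The permutation-equivariant J-function with input $t$ is
$$f(q)=1-q+t+\sum_{\alpha,k,\beta}Q^\beta\kappa_\alpha\;\chi\Big(X_{0,1+k,\beta}/S_k;\ \mathcal O^{vir}\otimes\frac{ev_0^*\kappa^\alpha}{1-q\mathcal L_0}\otimes\bigotimes_{i=1}^k ev_i^*t\Big),$$
where $\mathcal L_0$ is the cotangent line at the extra marked point. The coefficient of each monomial in $Q,x$ is a rational function of $q$ whose finite poles are roots of unity. Euler characteristics are integers, so its Taylor coefficients at $q=0$ have coordinates in $\mathbb Z[1/N]$.

We use Theorem 1 of [G], with all inputs equal to $t$. We combine it with the fact, recalled in [G, §3] (see also [GT]), that the cone of fake quantum K-theory is obtained from the cohomological cone by a multiplication operator independent of $Q$ and $x$. The tangent spaces of the cohomological cone are spanned by fundamental solutions of the quantum connection. The two statements we need are therefore as follows.

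**(G1)** There are a point $\tau=\tau(Q,x)\in H[[Q,x]]$ and an operator $M\in\operatorname{End}(H)((z))[[Q,x]]$ such that
$$z\,\partial_{x_\alpha}M=-M\circ(\partial_{x_\alpha}\tau\,*_\tau),\qquad f(e^z)\in z\mathcal T,\quad\text{where }\mathcal T=M(H\otimes\mathcal O).$$
At the origin, $M$ is multiplication by a unit of $H[[z]]$. Here $\mathcal T$ is the tangent space to the fake cone at $f$.

**(G2)** Let $\zeta\ne1$ be a root of unity of order $m$. Then $f(e^{z/m}/\zeta)$ lies in the $\mathcal O$-span $\mathcal T_\zeta$ of $\Delta_\zeta\Psi^m(\mathcal T)$. Here $\Delta_\zeta$ is multiplication by a unit of $H[[z]]$ independent of $Q$ and $x$.

Let $\sigma_\alpha$ be the substitution $x_\alpha\mapsto qx_\alpha$, and put $a_\alpha=x_\alpha\partial_{x_\alpha}\tau$. For a prime $p$, let $\mathrm{Fr}$ raise the monomials in $Q,x$ to the $p$-th power. It acts on matrices entry by entry.

**Lemma 1.2.** *The Jacobian $\partial\tau/\partial x$ is invertible at the origin. There are matrices $T_\alpha$ over $\mathbb Z[1/N][q][[Q,x]]$, equal to $1$ at the origin, with the following properties.*

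*(a) The matrix $\theta_\alpha=T_\alpha|_{q=1}$ equals $U^{-1}\exp(-a_\alpha*)U$. Here $U$ is an invertible matrix over $\mathbb C[[Q,x]]$, independent of $\alpha$, and at the origin it is multiplication by an element of $H$.*

*(b) Let $p$ be a prime and $\zeta$ a primitive $p$-th root of unity. Then*
$$C_\alpha:=T_\alpha\,\sigma_\alpha(T_\alpha)\cdots\sigma_\alpha^{p-1}(T_\alpha)\big|_{q=\zeta}=G^{-1}\,\mathrm{Fr}(\theta_\alpha)\,G .$$
*Here $G$ is an invertible matrix over $\mathbb C[[Q,x]]$, independent of $\alpha$. At the origin, $G^{-1}$ is $\Psi^p$ followed by multiplication by a unit of $H$.*

*Proof.* Write $f=zMw$ with $w\in H\otimes\mathcal O$. At the origin we have $Mw\equiv-1\bmod z$ and $\partial_{x_\alpha}f=\kappa_\alpha$. Differentiating and reducing modulo $z$ gives $\partial_{x_\alpha}\tau(0,0)=\kappa_\alpha$. This is the first assertion.

By (G1), for every rational number $b$,
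$$e^{bzx_\alpha\partial_{x_\alpha}}\circ M=M\circ e^{b(zx_\alpha\partial_{x_\alpha}-a_\alpha*)}.\tag{1.2}$$
So these shifts preserve $\mathcal T$. In particular $\sigma_\alpha$ does, when $q=e^z$. When $q=e^{z/m}/\zeta$, one checks on monomials that
$$\sigma_\alpha\circ\Psi^m=\Psi^m\circ e^{(z/m)x_\alpha\partial_{x_\alpha}}.\tag{1.3}$$
Hence $\sigma_\alpha$ also preserves $\mathcal T_\zeta$.

Let $S$ be the matrix with columns
$$\frac{f-\sigma_\alpha f}{(1-q)x_\alpha},\qquad\alpha=1,\dots,\rho .$$
It is a power series in $Q,x$, equal to $1$ at the origin. Its columns lie in $\mathcal T$ and in every $\mathcal T_\zeta$. Each of these modules has a basis which at the origin is a basis of $H[[z]]$. Hence the columns of $S$ form a basis of each of them.

Put $T_\alpha=S^{-1}\sigma_\alpha(S)$. Its coefficients are rational functions of $q$. By the preceding paragraph they are regular at all roots of unity, and they have no other finite poles. Thus they are polynomials. Expanding at $q=0$ shows that these polynomials lie in $\mathbb Z[1/N][q]$.

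For (a), write $S(e^z)=MU(z)$ with $U(z)$ invertible over $\mathcal O$, apply (1.2) with $b=1$, and put $z=0$.

For (b), write
$$S(\zeta e^{z/p})=\Delta_{1/\zeta}\,\Psi^p\big(S(e^z)\big)\,G(z),$$
where $\Psi^p$ is applied to each column and $G(z)$ is invertible over $\mathcal O$. Apply $\sigma_\alpha^p$ to both sides. By (1.3),
$$G(z)\cdot T_\alpha\,\sigma_\alpha(T_\alpha)\cdots\sigma_\alpha^{p-1}(T_\alpha)=\mathrm{Fr}(T_\alpha)|_{q=e^{pz}}\cdot\sigma_\alpha^p(G(z)).$$
At $z=0$ the substitution $\sigma_\alpha^p$ is the identity, and we obtain the formula with $G=G(0)$. The value of $G$ at the origin follows from that of $S$. ∎

For a prime $p\nmid N$ put $\pi=\zeta-1$. On $\mathbb Z_p[\zeta][[Q,x]]$, let $v$ be the minimum of the $\pi$-adic orders of the coefficients. It is a discrete valuation, with $v(p)=p-1$. Let $\mathcal V_p$ be the valuation ring of the completed fraction field. We write $C^{un}$ for the unipotent part of an invertible matrix $C$.

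**Lemma 1.3.** *For almost all $p$, the entries of $C_\alpha^{un}-1$ have valuation at least $p-\rho^2$.*

*Proof.* Drop the index $\alpha$ and put $u=q-1$. We work over $R[[u]]$, where $R=R_0[1/h]$. The nonzero element $h\in R_0$ will be enlarged finitely many times, independently of $p$. The automorphism $\sigma$ extends to $R[[u]]$ and is the identity modulo $u$.

For almost all $p$ we have $v(h)=0$, so $u\mapsto\pi$ defines a specialisation $R[[u]]\to\mathcal V_p$. After specialisation, $\sigma^p=1$ and $v(\sigma y-y)\ge v(y)+1$ for all $y$.

On $\mathcal E=\operatorname{Mat}_\rho(R[[u]])$ consider the $\sigma$-semilinear operator
$$\Phi(Y)=T\sigma(Y)T^{-1},\qquad\text{and put } D=\Phi-1 .$$
Modulo $u$, the operator $D$ is the linear map $\operatorname{Ad}\theta-1$. Choose $h$ so that $\mathcal E/u\mathcal E$ is the sum of two free modules on which this map is respectively nilpotent and invertible.

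This splitting lifts to a $\Phi$-stable splitting $\mathcal E=\mathcal E_0\oplus\mathcal E_1$. Indeed, the off-diagonal terms of order $u^k$ are removed by a change of basis $1+u^kY$. The equations for the two off-diagonal blocks of $Y$ have the form $D'Y-YD''=Z$, where one of $D',D''$ is nilpotent and the other is invertible. Such equations are always solvable.

After specialisation $\Phi^p=\operatorname{Ad}C$. Since $\Phi^p-1\equiv D^p\bmod\pi$, the operator $\operatorname{Ad}C-1$ is invertible on $\mathcal E_1\otimes\mathcal V_p$. By Lemma 1.2(b), the eigenvalue $1$ has the same multiplicity for $\operatorname{Ad}C$ as for $\operatorname{Ad}\theta$, namely $\operatorname{rk}\mathcal E_0$. Therefore $\Phi^p$ is unipotent on $\mathcal E_0\otimes\mathcal V_p$.

We claim that
$$(\Phi^p-1)\,\mathcal E_0\subset\pi^{p-\rho^2}\mathcal E\otimes\mathcal V_p .\tag{1.4}$$
Let $e$ be a member of a fixed basis of $\mathcal E_0$, and let
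$$D^ke=\sum_{i<k}b_iD^ie,\qquad k\le\rho^2,$$
be the first linear relation among $e,De,\dots$ over $(\operatorname{Frac}R)((u))$. Invert the leading coefficient of a nonzero maximal minor of $(e,\dots,D^{k-1}e)$. Then $b_i\in R((u))$. Invert also the leading coefficients of the nonzero $b_i$. Now the vectors $e,\dots,D^{k-1}e$ remain independent after specialisation, and $v(b_i)=\operatorname{ord}_ub_i$.

Put
$$s=\min\Big(1,\ \min_i\frac{\operatorname{ord}_ub_i}{k-i}\Big),$$
and give a vector $\sum_{i<k}y_iD^ie$ the weight $\min_i(v(y_i)+is)$. The formula
$$D(yD^ie)=\sigma(y)D^{i+1}e+(\sigma y-y)D^ie$$
shows that $D$ raises weights by at least $s$. In the expansion
$$\Phi^p-1=D^p+\sum_{0<j<p}\binom pjD^j,$$
the $j$-th term of the sum raises weights by at least $p-1+js$.

Suppose that $s<1$. Then $D$ induces a linear operator of degree $s$ on the associated graded module. It is a companion matrix with a nonzero coefficient, so it is not nilpotent. Since $p-1+js>ps$, the leading part of $\Phi^p-1$ is the $p$-th power of this operator. This contradicts the unipotence of $\Phi^p$. Hence $s=1$, and $(\Phi^p-1)e$ has weight at least $p$. As $D^ie\in\mathcal E$, this proves (1.4).

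Finally, extend $\mathcal V_p$ so that it contains the eigenvalues of $C$. Ratios of distinct eigenvalues are eigenvalues of $\operatorname{Ad}C$ on $\mathcal E_1$. So distinct eigenvalues remain distinct in the residue field. It follows that $\mathcal V_p^\rho$ is the direct sum of the generalised eigenspaces $W_j$ of $C$, and that $\mathcal E_0\otimes\mathcal V_p=\bigoplus\operatorname{End}W_j$.

By (1.4), $C|_{W_j}$ commutes with all of $\operatorname{End}W_j$ modulo $\pi^{p-\rho^2}$. It is therefore congruent to a scalar. For $p>\rho$, taking traces shows that this scalar may be taken to be the eigenvalue. The lemma follows. ∎

**Theorem 1.4.** *For every smooth projective variety $X$ one has $\ell(X)\le\dim X$.*

*Proof.* Let $k=\ell(X)$. By Lemmas 1.1 and 1.2 we may compute $k$ at the point $\tau(Q,x)$. Over the fraction field the $a_\alpha$ form a basis of the quantum algebra, so their nilpotent parts $n_\alpha$ span the nilradical. The unipotent part of $\exp(-a_\alpha)$ is $\exp(-n_\alpha)$, and $\exp(-n_\alpha)-1$ is $n_\alpha$ times a unit. By Lemma 1.2(a) there are therefore indices $\alpha_1,\dots,\alpha_k$ with
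$$\Pi=\prod_{i=1}^k(\theta_{\alpha_i}^{un}-1)\ne0 .$$

Choose a nonzero $h\in R_0$ such that $h\Pi$ is a polynomial in the $\theta_\alpha$ with coefficients in $R_0$. Conjugation and the field embedding $\mathrm{Fr}$ respect Jordan decompositions. So Lemma 1.2(b) gives
$$G^{-1}\mathrm{Fr}(h\Pi)\,G=\mathrm{Fr}(h)\prod_{i=1}^k(C_{\alpha_i}^{un}-1).\tag{1.5}$$
The left side is a polynomial in the $C_\alpha$ over $R_0$. Hence its entries are power series over $\mathbb Z[1/N][\zeta]$. By Lemma 1.3, for almost all $p$ every coefficient of these series is divisible by $\pi^{k(p-\rho^2)}$.

On the other hand $h\Pi=U^{-1}(y\,*)U$ for some nonzero $y\in H[[Q,x]]$. Let $\mu$ be a monomial of least order occurring in $y$, and let $y_0$ be its coefficient. The coefficient of $\mu$ in $h\Pi$ is cup product with $y_0$. In particular $y_0$ is a rational class, and it does not depend on $p$. The coefficient of $\mu^p$ in (1.5) is then cup product with $\Psi^p(y_0)$. Applying it to $1$, we see that the coordinates of $\Psi^p(y_0)$ are divisible by $\pi^{k(p-\rho^2)}$.

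For almost all $p$, the $\mathbb Z_{(p)}$-lattice spanned by the $\kappa_\alpha$ is the sum of its homogeneous parts, and no nonzero homogeneous component of $y_0$ is divisible by $p$ in it. Now $\Psi^p$ multiplies $H^{2j}$ by $p^j$, and $j\le n$. Hence
$$k(p-\rho^2)\le n(p-1)$$
for almost all $p$, and so $k\le n$. ∎

**Corollary 1.5.** *The number $\max(\ell(X),n-2)$ is a birational invariant of smooth projective $n$-folds. If $X$ is rational and $n\ge2$, then $\ell(X)\le n-2$.*

*Proof.* We follow the scheme of [KKPY]. Let $\widetilde X$ be the blow-up of $X$ along a smooth connected centre $Z$ of codimension $e\ge2$. Iritani's theorem [I1, Theorem 5.18 and Corollary 1.2] gives a homogeneous, formally invertible change of variables $\tilde\tau\mapsto(\tau,\varsigma_0,\dots,\varsigma_{e-2})$ whose differential is a ring isomorphism
$$(H^*(\widetilde X),*_{\tilde\tau})\cong(H^*(X),*_\tau)\times\prod_j(H^*(Z),*_{\varsigma_j}).$$
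The coefficients are power series in $Q_X$ and $\tilde\tau$ over Laurent polynomials in a root of one further variable $\mathfrak q$ of positive degree. The Novikov ring of $\widetilde X$ is embedded in this coefficient ring, and $Q_Z^\beta$ is sent to $Q_X^{i_*\beta}$ times a power of $\mathfrak q$.

Set the odd variables to zero and take even parts. By homogeneity, the $H^2$-components of $\tau$ and $\varsigma_j$ at the origin do not involve $\mathfrak q$. So Lemma 1.1 applies to each factor on the right, and
$$\ell(\widetilde X)=\max(\ell(X),\ell(Z)).$$
By Theorem 1.4, $\ell(Z)\le n-2$. Weak factorisation [AKMW] now gives the first assertion. The quantum cohomology of $\mathbb P^n$ is generically semisimple, so $\ell(\mathbb P^n)=0$. This gives the second. ∎

**Remarks.** 1. The bound of Theorem 1.4 is attained by every variety without rational curves. The bound of Corollary 1.5 is attained by the blow-up of $\mathbb P^n$ along a smooth complete intersection of codimension two without rational curves.

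2. The number $\ell(X)$ is invariant under deformation. If it exceeds $n-2$ for one member of a smooth family over a connected base, then every member is irrational.

## §2. Application

Let $X\subset P\to B$ be as in §0. Put $m=\dim B$ and $n=\dim X=m+r-c$. Assume that $n\ge3$ and that all the classes $K_X+L_j/d_j$ are nef. The general fibre of $X\to B$ has dimension $r-c\ge2$.

By the Lefschetz theorems, $H_2(X)=H_2(P)$, and there is an orthogonal decomposition $H=H_a\oplus V$. Here $H_a$ is the image of $H^*(P)$. The summand $V$ is the vanishing cohomology in degree $n$ if $n$ is even, and is zero if $n$ is odd. For $\tau\in H_a$, the subspace $H_a$ is closed under $*_\tau$ (see [I3, §2]). We write $\mathcal A_a$ for this algebra at the generic point of $H_a$.

We shall find a nonzero product of $n-1$ nilpotents along the image of the mirror map. We then move it in two steps to the generic point of $H$.

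The following observation will be used repeatedly. Consider a finite free commutative algebra over the ring of Puiseux series in $\varepsilon$ of nonnegative order, with algebraically closed field of coefficients. It is a product of *blocks*, one for each local factor of its special fibre $\varepsilon=0$. Two characters belong to the same block exactly when they agree at $\varepsilon=0$. Suppose that a block has only one character $\chi$, and that $y_1,\dots,y_k$ are elements of it whose reductions are nilpotent with nonzero product. Then $\prod(y_i-\chi(y_i))$ is a nonzero product of nilpotents. Thus:

(∗) *If a block has only one character, then $\ell$ of its generic fibre is at least $\ell$ of its special fibre.*

Let $E=c_1(X)+\sum(1-\frac12\deg\phi_\alpha)\tau^\alpha\phi_\alpha$ be the Euler field, where $\phi_\alpha$ is a homogeneous basis. The next lemma is standard.

**Lemma 2.1.** *Let $\chi$ be a character of the generic quantum algebra on $H$, or of $\mathcal A_a$, over an algebraic closure. Put $\lambda_\chi=\chi(E)$. Then $\partial_a\lambda_\chi=\chi(a)$ for every tangent vector $a$.*

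*Proof.* Homogeneity and potentiality of the product give $\partial_a(E*)=a*+[a*,\frac12\deg]$. Let $e$ be the projector onto the local factor of $\chi$, so that $\operatorname{rk}(e)\,\lambda_\chi=\operatorname{tr}(e\circ E*)$. Differentiate this identity. The operator $\partial_ae$ is off-diagonal with respect to $e$, so it contributes nothing to the trace. The commutator contributes nothing either, since $e$ commutes with $a*$. What remains is $\operatorname{tr}(e\circ a*)=\operatorname{rk}(e)\,\chi(a)$. ∎

Let $D$ run over the toric prime divisors of $P$, and let $\mathbb C[[y]]$ be the completed monoid ring of the effective curve classes of $P$. For $b\in H^2(P)$, let $\partial_b$ be the derivation with $\partial_by^d=(b\cdot d)y^d$. The symbol $\log y$ stands for the $H^2$-valued function with $\partial_b\log y=b$. Consider the $H_a$-valued series
$$I=e^{\log y/z}\sum_dy^dI_d,\qquad I_d=\prod_j\prod_{k=1}^{L_j\cdot d}(L_j+kz)\ \prod_D\frac{\prod_{k\le0}(D+kz)}{\prod_{k\le D\cdot d}(D+kz)} .$$

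We use the mirror theorem for toric complete intersections in the form which needs no positivity of $c_1$ ([CG], [I2], [CCIT]). It says that
$$I=M\,w .$$
Here $w\in H_a[z][[y]]$ has constant term $1$. The invertible operator $M$ is the fundamental solution at a point $\tau(y)\in\log y+H_a[[y]]$, where $\tau(y)-\log y$ has no constant term. It satisfies
$$z\partial_bM=M\circ(\tilde b\,*),\qquad\text{where }\tilde b=\partial_b\tau(y).$$

Let $\mathcal B=(H_a[[y]],*_{\tau(y)})$. The cup product ring $H_a$ is generated by $H^2$, so by Nakayama's lemma $\mathcal B$ is generated by the elements $\tilde b$. We write $\ell(\mathcal B)$ for the value of $\ell$ over the fraction field.

**Lemma 2.2.** *For every $\beta\in H_2(P,\mathbb Z)$, the following relation holds in $\mathcal B$ over the fraction field:*
$$\prod_{D\cdot\beta>0}\tilde D^{\,D\cdot\beta}\prod_{L_j\cdot\beta<0}\tilde L_j^{-L_j\cdot\beta}=y^\beta\prod_{D\cdot\beta<0}\tilde D^{-D\cdot\beta}\prod_{L_j\cdot\beta>0}\tilde L_j^{\,L_j\cdot\beta}.\tag{2.1}$$

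*Proof.* For $k\ge0$ put $[b,d]_k=\prod_{i=0}^{k-1}(b+(b\cdot d-i)z)$. Set $I_d=0$ if $d$ is not effective. For all $d\in H_2(P,\mathbb Z)$ we have
$$I_d\prod_{D\cdot\beta>0}[D,d]_{D\cdot\beta}\prod_{L_j\cdot\beta<0}[L_j,d-\beta]_{-L_j\cdot\beta}=I_{d-\beta}\prod_{D\cdot\beta<0}[D,d-\beta]_{-D\cdot\beta}\prod_{L_j\cdot\beta>0}[L_j,d]_{L_j\cdot\beta}.$$

To see this, add a scalar parameter to each $L_j$, and write its factor in $I_d$ as a ratio of semi-infinite products. Then the formula for $I_d$ makes sense for all $d$, and the identity is immediate. The formula gives zero for non-effective $d$, because the divisors $D$ with $D\cdot d<0$ then have empty intersection. So the parameter can be set to zero.

Now $z\partial_b$ acts on the $d$-th term of $I$ as $b+(b\cdot d)z$. The identity therefore gives a differential operator, polynomial in $z$ and the $z\partial_b$, which annihilates $I$. Its value at $z=0$ is the difference of the two sides of (2.1), with $z\partial_b$ in place of $\tilde b$. Since $z\partial_b\circ M=M\circ(z\partial_b+\tilde b\,*)$, that difference annihilates $w|_{z=0}$. This element is a unit of $\mathcal B$. ∎

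**Lemma 2.3.** $\ell(\mathcal B)\ge n-1$.

*Proof.* Let $\omega$ be the pull-back of an ample class of $B$, let $\beta_0$ be a line in a fibre of $P$, and let $\xi$ be a divisor class with $\xi\cdot\beta_0=1$. Substitute $y^\beta\mapsto\varepsilon^{\omega\cdot\beta}y^\beta$.

At $\varepsilon=0$ only multiples of $\beta_0$ survive. So for $b\in H^2(B)$ we have $\tilde b=b$, and $b\,*$ is cup product by the divisor axiom. Hence these $\tilde b$ are nilpotent and annihilate $\omega^m$. Relation (2.1) for $\beta_0$ gives
$$\omega^m\,\tilde\xi^{\,r}(\tilde\xi-y_0)=0,\qquad y_0=y^{\beta_0}\prod_jd_j^{d_j}.$$
The elements $\omega^m\tilde\xi^{\,i}$, $0\le i\le r-c$, are linearly independent, since they are so at $y=0$. Thus $\omega^m\tilde\xi^{\,r-c-1}(\tilde\xi-y_0)$ is nonzero, and it is annihilated by a power of every $\tilde b$, $b\in H^2(P)$. So the special fibre has a local factor in which all $\tilde b$ are nilpotent and
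$$\omega^m\tilde\xi^{\,r-c-1}\ne0 .$$
This is a product of $n-1$ nilpotents. By (∗), it is enough to show that every character $\chi$ of the corresponding block vanishes on all $\tilde b$.

Suppose not. Let $\gamma$ be the least order in $\varepsilon$ of $\chi(\tilde b)$ for $b\in H^2(P,\mathbb Q)$. It is finite and positive, and
$$W=\{b\in H^2(P,\mathbb Q):\operatorname{ord}\chi(\tilde b)>\gamma\}$$
is a proper subspace.

Let $\beta\in H_2(P,\mathbb Z)$ satisfy $D\cdot\beta\le0$ for all $D\in W$ and $L_j\cdot\beta\ge0$ for all $L_j\in W$. Apply $\chi$ to (2.1). Each divisor factor on the left has order exactly $\gamma$, and each on the right has order at least $\gamma$. Since $K_X=\sum L_j-\sum D$, we get $(\omega+\gamma K_X)\cdot\beta\le0$. By Farkas' lemma there are nonnegative rational numbers $\mu_D$ and $\mu'_j$ such that
$$\Theta:=\sum_{D\in W}\mu_DD=\omega+\gamma K_X+\sum_{L_j\in W}\mu'_jL_j .$$

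All $D\cdot\beta_0$ are nonnegative, so
$$\delta:=\Theta\cdot\beta_0=\sum\mu'_jd_j-\gamma\ge0 .$$
In particular some $L_j$ lies in $W$. Write $\mu'_jd_j=\gamma_j+\delta_j$ with nonnegative terms, where $\sum\gamma_j=\gamma$ and $\sum\delta_j=\delta$. Then
$$\Theta=\omega+\sum\gamma_j\,(K_X+L_j/d_j)+\sum\delta_j\,L_j/d_j .$$
By the nefness assumption, $\Theta$ is ample if $\delta>0$. If $\delta=0$, it is the pull-back of an effective invariant ample $\mathbb Q$-divisor on $B$.

On a smooth projective toric variety, the components of an effective invariant ample $\mathbb Q$-divisor span $H^2$. Indeed, the remaining toric divisors correspond to facets through one point of the moment polytope, so they belong to one cone of the fan. Thus if $\delta>0$, then $W=H^2(P,\mathbb Q)$. If $\delta=0$, then $W$ contains $H^2(B,\mathbb Q)$ and some $L_j$, and again $W=H^2(P,\mathbb Q)$. This is a contradiction. ∎

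**Lemma 2.4.** $\ell(\mathcal A_a)\ge\ell(\mathcal B)$.

*Proof.* Consider the quantum product on $H_a[[y,t]]$ at the point $\tau(y)+t$, where $t=\sum t^\alpha\phi_\alpha$ runs over the part of $H_a$ of degree different from $2$. This substitution is injective on series (1.1) restricted to $H_a$, as the terms of least order in $y$ show. So the generic fibre of this algebra computes $\ell(\mathcal A_a)$. The algebra is generated by the $\tilde b$.

Replace $t$ by $\varepsilon t$. The special fibre is then $\mathcal B$, up to extension of scalars. By (∗), it is enough to show that distinct characters $\chi_1,\chi_2$ cannot agree at $\varepsilon=0$.

Suppose that they do. By Lemma 2.1, $\psi=\lambda_{\chi_1}-\lambda_{\chi_2}$ is nonzero. Its order $\gamma$ is positive. By the same lemma, $(\chi_1-\chi_2)(\tilde b)=\partial_b\psi$, and this has order at least $\gamma$. The $\tilde b$ generate the algebra, so $\chi_1-\chi_2$ has order at least $\gamma$ on every element. Therefore
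$$\varepsilon\,\partial_\varepsilon\psi=\varepsilon\sum t^\alpha(\chi_1-\chi_2)(\phi_\alpha)$$
has order at least $\gamma+1$. But the left side has order exactly $\gamma$. ∎

It remains to deform in the directions of $V$. We use monodromy for this, as X. Hu does in [H].

**Lemma 2.5.** *If $n$ is even, the quantum product is equivariant under $O(V)$, acting trivially on $H_a$.*

*Proof.* Gromov–Witten invariants are invariant under deformation, so we may take $X$ general. It is then a very ample divisor in a smooth complete intersection of $L_1,\dots,L_{c-1}$. The quantum product is equivariant under the monodromy of a Lefschetz pencil, and by [De, §4.4] this monodromy group is either finite or Zariski dense in $O(V)$.

If it is finite, the theorem of the fixed part shows that the Picard–Lefschetz reflections preserve the Hodge structure. Then $V$ is of type $(n/2,n/2)$. Since $n\ge4$, it is enough to prove that $H^{n-1,1}(X)=H^1(X,T_X\otimes K_X)$ is nonzero.

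If this group vanished, the map
$$H^0(X,T_P\otimes K_X)\to\bigoplus_jH^0(X,K_X+L_j)$$
would be onto. Restrict it to a general fibre $F\subset\mathbb P^r$, on which $K_X$ is $\mathcal O(-1)$. The class $K_X+L_j$ is ample on $P$, because $d_j\ge2$. So its sections restrict onto $H^0(\mathbb P^r,\mathcal O(d_j-1))$ for a torus-invariant fibre of $P$, and hence for a general one. We would obtain a surjection
$$H^0(F,T_P(-1))\to\bigoplus_jH^0(F,\mathcal O(d_j-1)).$$
Since $\dim F\ge2$, the Euler sequence shows that the source has dimension $r+1$. The target is larger, because either $c\ge2$ or $d_1=r\ge3$. ∎

**Lemma 2.6.** $\ell(X)\ge n-1$.

*Proof.* For odd $n$ this follows from Lemmas 2.3 and 2.4. Let $n\ge4$ be even. Consider the quantum algebra at $\tau+\varepsilon s$, with $\tau\in H_a$ and $s\in V$ generic. Its special fibre contains $\mathcal A_a$. By Lemmas 2.3 and 2.4 there are nilpotents $y_1,\dots,y_{n-1}\in\mathcal A_a$ whose product is nonzero in some local factor of the special fibre. The corresponding block has rank at least $n\ge4$. Let $\chi_1,\chi_2,\dots$ be its characters. By (∗), we may assume that there are at least two.

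Put $\eta=\frac12(\varepsilon s,\varepsilon s)$, and normalise orders so that $\operatorname{ord}\eta=1$. By Lemma 2.5, the characteristic polynomial of $E*$ depends on $\varepsilon s$ only through $\eta$. So its roots $\lambda_{\chi_i}$ are Puiseux series in $\eta$ with coefficients depending only on $Q$ and $\tau$. For $i\ne j$, the difference $\lambda_{\chi_i}-\lambda_{\chi_j}$ is nonzero by Lemma 2.1. Let $\gamma_{ij}>0$ be its order.

Define $z_i$ by $(z_i,a)=\chi_i(a)$, where $(\ ,\ )$ is the Poincaré pairing. Then $a*z_i=\chi_i(a)z_i$ for all $a$, so $z_i$ lies in the socle of the local factor of $\chi_i$. Hence $(z_i,z_j)=0$ for $i\ne j$. Also $\nu_i=(z_i,z_i)=\chi_i(z_i)$ is nonzero exactly when this factor is one-dimensional. In that case its idempotent is $z_i/\nu_i$.

By Lemma 2.1, $z_i$ is the gradient of $\lambda_{\chi_i}$. For functions $\psi,\psi'$ of $\tau$ and $\eta$ we have
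$$(\operatorname{grad}\psi,\operatorname{grad}\psi')=(\operatorname{grad}_\tau\psi,\operatorname{grad}_\tau\psi')+2\eta\,\partial_\eta\psi\,\partial_\eta\psi'.$$
Consequently
$$\operatorname{ord}\,(z_i-z_j,\ z_k-z_l)=\gamma_{ij}+\gamma_{kl}-1\qquad(i\ne j,\ k\ne l).\tag{2.2}$$
In particular these pairings are nonzero.

Four distinct characters would give $(z_1-z_2,z_3-z_4)=0$, against (2.2). If there were exactly three, (2.2) would give $\nu_i\ne0$ for all $i$, and the block would have rank $3$. So there are two. By (2.2), $\nu_1+\nu_2\ne0$, and we may assume that the factor of $\chi_1$ is one-dimensional. The factor of $\chi_2$ is then not one-dimensional. Thus $\nu_2=0$ and $\operatorname{ord}\nu_1=2\gamma_{12}-1$.

Let $e_1,e_2$ be the two idempotents, and put
$$Y=\prod_{i=1}^{n-1}\big(y_i-\chi_2(y_i)\big).$$
The element $(e_1+e_2)*Y$ is nonzero at $\varepsilon=0$. The vectors $y_i$ are tangent to $H_a$, so by Lemma 2.1 each $(\chi_1-\chi_2)(y_i)$ has order at least $\gamma_{12}$. Hence $e_1*Y=\chi_1(Y)z_1/\nu_1$ has order at least
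$$(n-1)\gamma_{12}-(2\gamma_{12}-1)>0 .$$
It follows that $e_2*Y\ne0$. This is a product of $n-1$ nilpotents in the factor of $\chi_2$. ∎

**Corollary 2.7.** *Let $X\subset P\to B$ be a smooth complete intersection as in §0. If $\dim X\ge3$ and $K_X+L_j/d_j$ is nef for every $j$, then $X$ is not rational.*

*Proof.* If $X$ were rational, Lemma 2.6 and Corollary 1.5 would give $n-1\le\ell(X)\le n-2$. ∎

**Remarks.** 1. For a hypersurface of bidegree $(a,r)$ in $\mathbb P^m\times\mathbb P^r$, the condition reads $(r+1)a\ge r(m+1)$. For cubic surface bundles it is $4a\ge3(m+1)$. For quartic del Pezzo fibrations cut out in $\mathbb P^m\times\mathbb P^4$ by two divisors of bidegree $(a,2)$, it is $5a\ge2(m+1)$. When $B$ is a point, the condition is empty.

2. Over $B=\mathbb P^1$ the result is sharp. Let $\omega$ and $\xi$ generate the nef cone of $P$, with $\omega$ the class of a fibre. The horizontal toric divisors are $\xi-b_i\omega$ with $b_i\ge0$, and $L_j=d_j\xi+a_j\omega$ with $a_j\ge1$. Then
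$$K_X+L_j/d_j=\Big(\sum_ib_i+\sum_ia_i-2+a_j/d_j\Big)\,\omega .$$
This class is nef except when $X$ is a hypersurface of bidegree $(1,r)$ in $\mathbb P^1\times\mathbb P^r$. That hypersurface is rational.
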